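\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title[The endpoint of the Stein--Rota maximal theorem]{The endpoint of the Stein--Rota maximal theorem: $L\log\log L$ inequalities for one parameter families of symmetric operators and for free group actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The inequalities of Dom\'inguez--Milman for one parameter families of operators rest on maximal and pointwise theorems that may break down at $p=1$. We find the exact endpoint of these theorems for symmetric semigroups. The maximal operator of every symmetric contraction semigroup satisfies a weak-type $L\log\log L$ inequality with an absolute constant, and almost everywhere convergence holds in this class. Corresponding results hold for the powers of a symmetric contraction and for spherical averages of free group actions, improving the $L\log L$ theorems of Rota and Bufetov. In all three settings the condition is necessary as well as sufficient: every nonnegative integrable function outside $L\log\log L$ has the distribution of a function whose averages diverge almost everywhere in a suitable system.
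\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Dom\'inguez and Milman \cite{DM} placed the formula of Brezis--Van Schaftingen--Yung \cite{BVY} in an abstract setting. Let $(X,m)$ be a $\sigma$-finite measure space, let $\{T_t:t>0\}$ be operators on $L^p(X,m)$, and write $T^*f=\sup_{t>0}|T_tf|$. They proved that (cf. \cite[Theorem 1.1]{DM})
\[
\sup_{\lambda>0}\lambda^p\iint_{|T_tf(x)|>\lambda t^{\gamma/p}}t^{\gamma-1}\dd t\dd m(x)\le\frac1\gamma\|T^*f\|_p^p,\qquad\gamma>0,
\]
together with a lower bound in terms of $\lim_{t\to0+}T_tf$, when this limit exists almost everywhere. Their method thus needs a maximal theorem and a pointwise theorem, and they observe that the required maximal bound is typically missing when $p=1$. One of their most general examples is the class of symmetric Markov semigroups (cf. \cite[Section 3.4]{DM}). The purpose of this paper is to determine what remains of the two theorems at the endpoint for that class.

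By a \emph{symmetric contraction} we mean a self-adjoint operator on $L^2(X,m)$ that is contractive in the norms of $L^1$ and $L^\infty$. We shall treat three families of operators together.
\begin{enumerate}[\upshape(a)]
\item A semigroup $\{T_t\}$ of symmetric contractions, strongly continuous on $L^2(X,m)$.\footnote{Suprema and limits are taken over rational $t$. For $f\in L^2$ the function $t\mapsto T_tf(x)$ has a continuous version on $(0,\infty)$ (cf. \cite[Chapter III]{St70}). By \eqref{main} this extends to $L\log\log L$, so the convention is harmless there.}
\item The powers $\{P^n\}$ of a symmetric contraction $P$.
\item The spherical averages
\[
\sigma_nf(x)=\frac1{\#\{g:|g|=n\}}\sum_{|g|=n}f(gx)
\]
of a measure-preserving action of the free group $\mathbb F_k$, $k\ge2$, on a probability space $(X,m)$. Here $|g|$ is the word length.
\end{enumerate}

For (a) and (b) the maximal and pointwise theorems in $L^p$, $p>1$, are due to Stein \cite{St61,St70}. For Markov operators, Rota's martingale dilation \cite{Rota} extends the pointwise theorem to $L\log L$, and Ornstein \cite{Orn} showed that it fails in $L^1$ in case (b). The history of (c) is parallel. Nevo--Stein \cite{NS} treated $p>1$, Bufetov \cite{Buf} reached $L\log L$ by means of Rota's theorem, and Tao \cite{Tao} adapted Ornstein's construction to obtain a counterexample in $L^1$.

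These results leave open the classes between $L^1$ and $L\log L$, such as $L(\log L)^\alpha$ with $0<\alpha<1$, and to our knowledge this gap had not been closed. It turns out that the threshold lies far below $L\log L$. Let
\[
\Psi(t)=t\log\log(e^e+t),\qquad L\log\log L=\Big\{f:\int_X\Psi(|f|)\dd m<\infty\Big\}.
\]
The function $\Psi$ is convex, and $\Psi(t)\ge t$.

\begin{theorem}\label{ThmMain}
Let $T^*f$ denote $\sup_t|T_tf|$, $\sup_n|P^nf|$ or $\sup_n|\sigma_nf|$, in cases {\upshape(a)}, {\upshape(b)} and {\upshape(c)} respectively. Then
\begin{equation}\label{main}
m(\{T^*f>\lambda\})\le C\int_X\Psi\Big(\frac{|f|}\lambda\Big)\dd m,\qquad\lambda>0.
\end{equation}
The constant is absolute in cases {\upshape(a)} and {\upshape(b)}, and depends only on $k$ in case {\upshape(c)}. Moreover, if $f\in L\log\log L$, then $T_tf\to f$ a.e. as $t\to0+$, and the sequences $P^{2n}f$ and $\sigma_{2n}f$ converge a.e.
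\end{theorem}

No weaker condition on the distribution of $f$ is sufficient.

\begin{theorem}\label{ThmConverse}
Let $f\ge0$ be integrable on $(0,1)$, and suppose that $f\notin L\log\log L$. In each of the cases {\upshape(a)}, {\upshape(b)}, {\upshape(c)} there exist a probability space, a family of Markov operators of the given kind, and a function $F$ with the same distribution as $f$, such that, respectively,
\[
\limsup_{t\to0+}T_tF=\infty,\qquad\limsup_{n\to\infty}P^{2n}F=\infty,\qquad\limsup_{n\to\infty}\sigma_{2n}F=\infty\qquad\text{a.e.}
\]
\end{theorem}

Let us indicate where the two logarithms come from. Suppose that $P$ is a symmetric Markov operator, $0\le f\le M$, and $\lambda=1$. On each dyadic block of times, the spectral theorem approximates $n\mapsto P^{2n}f$ by a polynomial of degree about $\log M$, with negligible error. Hence only about $(\log M)^2$ times per block matter.

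Next, the truncations $w_n=\min\{P^nf,1\}$ satisfy $w_{n+1}\ge Pw_n$. They therefore solve a discrete heat equation with a nonnegative source, of total mass at most $\|f\|_1$. Rota's dilation controls the part of $w_n$ that entered long before time $n$. For the part that entered recently we use the dyadic splitting of Rademacher and Menshov, whose depth is about $\log\log M$. Each block of the splitting is charged only for its mass and for the entropy that it loses, and these losses telescope.

The proof of Theorem \ref{ThmConverse} uses the idea of delaying the arrival of mass, which is due to Ornstein and is also central in \cite{Tao}. We use the delays to imitate a heat source that travels along a space-filling curve in the plane. The logarithmic singularity of the planar Green function then gives a lower bound that matches \eqref{main}.

Sections \ref{SecUpper} and \ref{SecLower} contain the proofs of Theorems \ref{ThmMain} and \ref{ThmConverse}, and are independent of each other. Section \ref{SecAppl} collects applications, among them a weak-type $(1,1)$ inequality along lacunary times.\footnote{We write $A\lesssim B$ if $A\le CB$ with an absolute constant $C$, which may depend on $k$ in case (c).}

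\section{Weak-type estimates at the endpoint: Proof of Theorem \ref{ThmMain}}\label{SecUpper}

For $F\ge0$ and $\varepsilon\ge0$ we set
\[
[F]_\varepsilon=\int(F-\varepsilon)_+ .
\]
This quantity increases with $F$ and decreases with $\varepsilon$. We shall use repeatedly that, for $c>0$,
\begin{equation}\label{rules}
\Big[\sum_iF_i\Big]_{\sum_i\varepsilon_i}\le\sum_i[F_i]_{\varepsilon_i},\qquad
\Big[\sup_iF_i\Big]_\varepsilon\le\sum_i[F_i]_\varepsilon,\qquad
[cF]_{c\varepsilon}=c[F]_\varepsilon .
\end{equation}
A \emph{dyadic block} is an interval $[2^j,2^{j+1})$, $j\ge0$.

Let $P$ and $P^*$ be Markov kernels on a finite measure space $(Y,\mu)$ which are adjoint to each other on $L^2(\mu)$. In particular, both preserve $\mu$. We consider the following weak form of symmetry: there exist $b\in\{0,1\}$ and an operator $J$ of composition with a measure-preserving map, such that
\begin{equation}\label{R}
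P^ng\le2J(P^*)^nP^bg\qquad\text{for all }n\ge1,\ g\ge0.
\end{equation}
If $P=P^*$, this holds with $J=I$ and $b=0$.

The theorem will follow from two propositions. The first handles sparse sets of times, and the second reduces matters to such sets.

\begin{proposition}\label{PropSparse}
Assume \eqref{R}. Let $K\ge1$ be an integer, and let $\cN$ be a set of nonnegative integers with at most $2^K$ points in each dyadic block. Then, for bounded $f\ge0$ and $0<\varepsilon\le1$,
\[
\Big[\sup_{n\in\cN}\min\{P^nf,1\}\Big]_\varepsilon\lesssim\Big(K+\log\frac1\varepsilon\Big)\|f\|_1.
\]
\end{proposition}

\begin{proposition}\label{PropSample}
Let $A_n=S^nU+R_n$, $n\ge0$, be operators on real $L^2$, where $S$ is self-adjoint with spectrum in $[0,1]$, $\|U\|\le c$, and $\|R_n\|\le c(3/4)^n$. For every integer $r\ge1$ there is a set $\cN_r$, with at most $9r^2$ points in each dyadic block, such that for each $f\in L^2$,
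\[
\sup_n|A_nf|\le2\sup_{n\in\cN_r}|A_nf|+G,\qquad\text{with }G\ge0,\quad\|G\|_2\lesssim c\,3^{-r}\|f\|_2.
\]
\end{proposition}

Their proofs are given in Sections \ref{SubSparse} and \ref{SubSample}. We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{ThmMain}]
\emph{Step 1: Reductions.} Inequality \eqref{main} in case (a) follows from case (b), by taking $P=T_{1/l!}$ and letting $l\to\infty$.

In case (b) it suffices to estimate $\max_{n\le N}|P^nf|$ for integrable simple functions $f$, uniformly in $N$. Let $E$ be the orthogonal projection onto the span of the indicators of finitely many disjoint sets of finite measure. We can choose these sets so that $Ef=f$ and $\|EP^nf-P^nf\|_2$ is as small as we wish for all $n\le N$. Then $(EPE)^nf$ approximates $P^nf$ in $L^2$ for $n\le N$, so we may replace $P$ by $EPE$.

Thus $X$ may be taken finite, and $P$ is a matrix with $m_x|p_{xy}|=m_y|p_{yx}|$ and $\sum_y|p_{xy}|\le1$. Replace $p_{xy}$ by $|p_{xy}|$, increase the diagonal until the row sums equal $1$, and replace $f$ by $|f|$. This can only increase the maximal function. So in case (b) we may assume that $P$ is a symmetric Markov kernel on a finite set.

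In case (c) put $q=2k-1$. We have $\sigma_0=I$ and
\begin{equation}\label{recurrence}
(q+1)\sigma_n\sigma_1=q\sigma_{n+1}+\sigma_{n-1},\qquad n\ge1.
\end{equation}
Hence $\sigma_{2n+1}f\le2\sigma_{2n}\sigma_1f$ for $f\ge0$. Likewise $P^{2n+1}f=P^{2n}Pf$. By Jensen's inequality and $\Psi(2t)\lesssim\Psi(t)$, it is enough in both cases to treat even times. From now on $f\ge0$, $A_n$ denotes $P^{2n}$ or $\sigma_{2n}$, and $A^*f=\sup_nA_nf$.

\emph{Step 2: The two propositions apply.} We claim that $A_n$ has the form required in Proposition \ref{PropSample}, with $c\lesssim1$, and that
\begin{equation}\label{sparseA}
\Big[\sup_{n\in\cN}\min\{A_nf,1\}\Big]_\varepsilon\lesssim\Big(K+\log\frac1\varepsilon\Big)\|f\|_1
\end{equation}
for $\cN$, $K$, $f$, $\varepsilon$ as in Proposition \ref{PropSparse}. In case (b), take $S=P^2$, $U=I$, $R_n=0$, and apply Proposition \ref{PropSparse} to the set $2\cN$.

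In case (c) we use the non-backtracking operator and its reversal identity, as in \cite{Buf}. Let $\Sigma$ consist of the generators and their inverses, with the uniform probability, and let $Y=X\times\Sigma$. Define
\[
Jg(x,s)=g(sx,s^{-1}),\qquad Bg(x,s)=\frac1q\sum_{s'\ne s}g(x,s'),\qquad P=JB.
\]
Then $J^2=I$, $P^*=BJ=JPJ$, and $B^2=\frac1qI+\frac{q-1}qB$. Therefore, on nonnegative functions,
\[
J(P^*)^nP=P^nJP=P^{n-1}JB^2\ge\frac{q-1}qP^n,
\]
which gives \eqref{R} with $b=1$. If $\tilde f(x,s)=f(x)$, then $\sigma_nf(x)$ is the average of $P^n\tilde f(x,s)$ over $s\in\Sigma$. In particular it is at most $\max_sP^n\tilde f(x,s)$. So \eqref{sparseA} follows from Proposition \ref{PropSparse} and \eqref{rules}, with a loss of a factor $2k$.

By \eqref{recurrence}, $\sigma_n=\varphi_n(\sigma_1)$ for a polynomial $\varphi_n$ with the parity of $n$. For $x\in[0,1]$ let $z_\pm$ be the roots of $qz^2-(q+1)xz+1$. Either both have modulus $q^{-1/2}$, or $0<z_-<q^{-1/2}<z_+\le1$. Solving the recurrence gives, for $n\geq 1$,
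\[
\varphi_n(x)=xd_n-q^{-1}d_{n-1},\qquad d_n=\sum_{0\le i<n}z_+^iz_-^{n-1-i}.
\]
If $|z_+|\le3/4$, this is $O(n(3/4)^n)$. If $z_+>3/4$, then $z_+-z_-\ge3/4-3^{-1/2}>0$, and $\varphi_n=c_+z_+^n+c_-z_-^n$ with $c_\pm$ bounded. Thus, uniformly on $[0,1]$,
\[
\varphi_{2n}=c_+z_+^{2n}\mathbf 1_{\{|z_+|>3/4\}}+O((3/4)^n).
\]
The functional calculus of $|\sigma_1|=(\sigma_1^2)^{1/2}$ now provides $S$, $U$ and $R_n$.

\emph{Step 3: Bounded functions.} We show that, for $j\ge1$,
\begin{equation}\label{layer}
0\le f\le\exp(2^j)\quad\Longrightarrow\quad\big[\min\{A^*f,1\}\big]_{2^{-j-1}}\lesssim j\|f\|_1.
\end{equation}
Apply Proposition \ref{PropSample} with $r=2^j$. It gives
\[
\min\{A^*f,1\}\le2\sup_{n\in\cN_r}\min\{A_nf,1\}+G,\qquad
\|G\|_2^2\lesssim9^{-r}e^r\|f\|_1\le2^{-j}\|f\|_1.
\]
Take $\varepsilon=2^{-j-3}$. Then $[G]_\varepsilon\le\varepsilon^{-1}\|G\|_2^2\lesssim\|f\|_1$, and \eqref{sparseA} applies to $\cN_r$ with $K=2j+4$. Since $3\varepsilon\le2^{-j-1}$, \eqref{layer} follows from \eqref{rules}.

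\emph{Step 4: Summation.} By homogeneity we may take $\lambda=1$. Let $f_1=f\mathbf 1_{\{f\le e^2\}}$, and for $j\ge2$ let $f_j=f\mathbf 1_{\{\exp(2^{j-1})<f\le\exp(2^j)\}}$. At a point where $A^*f>1$ we have $\sum_j\min\{A^*f_j,1\}\ge1$, and hence
\[
\sum_{j\ge1}\big(\min\{A^*f_j,1\}-2^{-j-1}\big)_+\ge\frac12 .
\]
Integrating and using \eqref{layer}, we obtain
\[
m(\{A^*f>1\})\lesssim\sum_{j\ge1}j\|f_j\|_1\lesssim\int_X\Psi(f)\dd m.
\]
This proves \eqref{main}.

Finally, let $f\in L\log\log L$. The pointwise assertions hold for $f\mathbf 1_{\{|f|\le M\}}\in L^2$ (cf. \cite{St61,St70,NS}). By \eqref{main}, $T^*(f\mathbf 1_{\{|f|>M\}})\to0$ in measure as $M\to\infty$. Hence they hold for $f$.
\end{proof}

\subsection{Proof of Proposition \ref{PropSparse}}\label{SubSparse}

Put $\eta=\varepsilon/(2K+2)$, so that $\log(1+1/\eta)\lesssim K+\log(1/\varepsilon)$. For bounded $h\ge0$ we define the entropy
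\[
H(h)=\int_Y\Phi(h)\dd\mu,\qquad\Phi(s)=\int_0^s\log\Big(1+\frac u\eta\Big)\dd u.
\]
The function $\Phi$ is nonnegative and convex, and it differs from $(s+\eta)\log(s+\eta)$ by an affine function. By Jensen's inequality, $H(Ph)\le H(h)$. From $\Phi(s+s')\le\frac12\Phi(2s)+\frac12\Phi(2s')$ and $\Phi'(2u)\le\Phi'(u)+\log2$ we get
\begin{equation}\label{merge}
H(h+h')\le H(h)+H(h')+\|h+h'\|_1.
\end{equation}

We use Rota's dilation. Let $(Z_n)_{n\ge0}$ be the Markov chain with initial measure $\mu$ and transition kernel $P^*$. We write $\PP$ for its law, of total mass $\mu(Y)$, and $\E$ for the corresponding integral. Then
\[
M_n:=P^nh(Z_n)=\E[h(Z_0)\mid Z_n,Z_{n+1},\dots]
\]
is a reverse martingale, and
\begin{equation}\label{dilation}
(P^*)^ng(Z_0)=\E[g(Z_n)\mid Z_0].
\end{equation}

We also record a consequence of \eqref{R}. For $n\ge2$ write $n+b=2a+i$ with $i\in\{0,1\}$. Then $a\ge1$, $a+i\le n$ and $n-a\ge n/4$. Applying \eqref{R} to the first factor of $P^aP^{n-a-s}$ yields
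\begin{equation}\label{split}
P^{n-s}g\le2J(P^*)^aP^{a+i-s}g,\qquad0\le s\le n/4,\quad g\ge0.
\end{equation}

\emph{Step 1: A maximal inequality in terms of lost entropy.} We claim that, for every $N\geq 1$,
\begin{equation}\label{local}
\Big[\max_{0\le n\le N}P^nh\Big]_{2\eta}\lesssim\|h\|_1+H(h)-H(P^Nh).
\end{equation}
The argument is a variant of the usual proof of Doob's $L\log L$ inequality. Let $W_n=\eta+M_n$ and $W^*=\max_{n\le N}W_n$. Doob's inequality, applied on the event $\{W_N\le\lambda\}$, gives
\[
\lambda\,\PP(W_N\le\lambda<W^*)\le\E[W_0;\,W_N\le\lambda<W^*].
\]
Divide by $\lambda$ and integrate over $\lambda>0$. Since $\E W_0=\E W_N$ and $\E[W_0\log W_N]=\E[W_N\log W_N]$, we find
\[
\E(W^*-W_0)\le\E\Big[W_0\log\frac{W^*}{W_N}\Big]=\E\Big[W_0\log\frac{W^*}{W_0}\Big]+H(h)-H(P^Nh).
\]
Now $u-1-\log u\ge(u/2-1)_+$ for $u\geq 1$. Hence $\E(W^*-2W_0)_+\le2(H(h)-H(P^Nh))$. Moreover, $W^*-2W_0=\max_{n\le N}M_n-\eta-2M_0$. By \eqref{dilation} and Jensen's inequality, it follows that
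\[
\Big[\max_{n\le N}(P^*)^nP^nh\Big]_\eta\le\E\Big(\max_{n\le N}M_n-\eta\Big)_+\le2\|h\|_1+2\big(H(h)-H(P^Nh)\big).
\]
Apply this with $P^ih$ and $N-i$ in place of $h$ and $N$, for $i=0,1$, and use \eqref{split} with $s=0$. This bounds the terms $2\le n\le N$ in \eqref{local}. The terms $n=0,1$ contribute at most $2\|h\|_1$.

\emph{Step 2: Several sources.} Let $t_1<\dots<t_L$ be integers, with $L\le2^K$, and let $0\le\nu_l\le1$ be functions. Put
\[
v_l=\sum_{l'\le l}P^{t_l-t_{l'}}\nu_{l'},\qquad\alpha=\sum_l\|\nu_l\|_1.
\]
We claim that
\begin{equation}\label{sources}
\Big[\max_lv_l\Big]_{2K\eta}\lesssim\big(K+\log(1+1/\eta)\big)\alpha.
\end{equation}
By adding zero sources we may assume that $L=2^K$. Consider the sets $I$ obtained from $\{1,\dots,L\}$ by repeated halving. Let $t_I=\max_{l\in I}t_l$ and $h_I=\sum_{l\in I}P^{t_I-t_l}\nu_l$. If $I$ has left half $I_-$ and right half $I_+$, let
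\[
N_I=t_I-t_{I_-},\qquad F_I=\max_{n\le N_I}P^nh_{I_-}.
\]
The indices smaller than $l$ are partitioned by the sets $I_-$ for which $l\in I_+$, and there is at most one such $I$ of each size. Therefore
\[
\max_lv_l\le\sum_l\nu_l+\sum_{d=1}^K\max_{\#I=2^d}F_I .
\]
Also, $\sum_{\#I>1}\|h_I\|_1=K\alpha$. So \eqref{rules} and \eqref{local} give
\[
\Big[\max_lv_l\Big]_{2K\eta}\lesssim K\alpha+\sum_{\#I>1}\big(H(h_{I_-})-H(P^{N_I}h_{I_-})\big).
\]
Since $h_I=P^{N_I}h_{I_-}+h_{I_+}$, inequality \eqref{merge} shows that
\[
H(h_{I_-})-H(P^{N_I}h_{I_-})\le H(h_{I_-})+H(h_{I_+})-H(h_I)+\|h_I\|_1.
\]
When we sum over $I$, the entropies on the right telescope. The sum is thus at most $\sum_lH(\nu_l)+K\alpha$. Finally, $H(\nu_l)\le\log(1+1/\eta)\|\nu_l\|_1$ because $\nu_l\le1$. This proves \eqref{sources}.

\emph{Step 3: Recent mass and old mass.} Let $w_n=\min\{P^nf,1\}$. Then $P^sw_n\le w_{n+s}$. In particular $\beta(n)=\|w_n\|_1$ is nondecreasing, and $\beta(n)\le\|f\|_1$. The times $n\le3$ contribute at most $4\|f\|_1$ to the quantity to be estimated. For $j\ge2$ and $n\in\cN\cap[2^j,2^{j+1})$, put $s=2^{j-2}$ and write
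\[
w_n=w_n'+w_n'',\qquad w_n''=P^{n-s}w_s.
\]

To treat $w_n'$, let $t_1<\dots<t_L$ be the points of $\cN$ in this block, and let $t_0=s$. The functions $\nu_l=w_{t_l}-P^{t_l-t_{l-1}}w_{t_{l-1}}$ take values in $[0,1]$. In the notation of Step 2,
\[
v_l=w'_{t_l},\qquad\alpha=\beta(t_L)-\beta(s)\le\beta(2^{j+1})-\beta(2^{j-2}).
\]
These differences sum over $j$ to at most $3\|f\|_1$. By \eqref{sources} and \eqref{rules},
\begin{equation}\label{recent}
\Big[\sup_nw_n'\Big]_{2K\eta}\lesssim\big(K+\log(1+1/\eta)\big)\|f\|_1.
\end{equation}

To treat $w_n''$, note that \eqref{split} gives $w_n''\le2J(P^*)^aw_{a+i}$. Fix $i\in\{0,1\}$, and let $M^*$ be the supremum of the reverse martingale associated with $h=P^if$. By \eqref{dilation}, for every $a$,
\[
(P^*)^aw_{a+i}(Z_0)=\E[\min\{M_a,1\}\mid Z_0]\le\E[\min\{M^*,1\}\mid Z_0].
\]
Doob's weak-type inequality yields
\[
\E(\min\{M^*,1\}-\eta)_+=\int_\eta^1\PP(M^*>\lambda)\dd\lambda\le\log(1/\eta)\|f\|_1.
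\]
Hence $[\sup_nw_n'']_{2\eta}\le4\log(1/\eta)\|f\|_1$. Since $2K\eta+2\eta=\varepsilon$, adding this to \eqref{recent} completes the proof.\qed

\subsection{Proof of Proposition \ref{PropSample}}\label{SubSample}

We put $0$ in $\cN_r$ and define the rest of the set block by block. Let $N=2^j$. If $N<4r^2$, we include all the integers of $[N,2N)$. If $N\ge4r^2$, we include those of the form $N+id$, where $d=\lfloor N/(4r^2)\rfloor\ge N/(8r^2)$. Each block receives at most $9r^2$ points.

Only the blocks with $N\ge4r^2$ need an argument. If $Q$ is a polynomial of degree less than $r$, Markov's inequality gives $\max|Q'|\le(2r^2/N)\max|Q|$ on $[N,2N]$. Every point of this interval is within $N/(4r^2)$ of a chosen point, so
\begin{equation}\label{markov}
\max_{[N,2N]}|Q|\le2\max_{\cN_r\cap[N,2N)}|Q|.
\end{equation}

Write $S=e^{-D}$, where $D$ takes the value $+\infty$ on $\ker S$. Let $\psi_l(x)=x^le^{-x}/l!$, with $\psi_l(\infty)=0$, so that $0\le\psi_l\le1$. Taylor's formula at $t_N=3N/2$ gives, for $n\in[N,2N)$,
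\[
S^n=\sum_{l\ge0}\Big(\frac{t_N-n}{t_N}\Big)^l\psi_l(t_ND),\qquad\Big|\frac{t_N-n}{t_N}\Big|\le\frac13 .
\]
Consequently, for a.e. $x$, the sequence $A_nf(x)$ differs on this block from a polynomial in $n$ of degree less than $r$ by at most $G_0(x)$, where
\[
G_0=\sum_{l\ge r}3^{-l}\Big(\sum_{N\text{ dyadic}}|\psi_l(t_ND)Uf|^2\Big)^{1/2}+\sum_{n\ge4r^2}|R_nf|.
\]
By \eqref{markov}, the required pointwise inequality holds with $G=3G_0$.

For $l\ge1$ the function $\psi_l$ is unimodal and $\int_0^\infty\psi_l(x)\dd x/x=1/l$. Thus $\sum_N\psi_l(t_Nx)^2\lesssim1$, uniformly in $l$ and $x$. By the spectral theorem,
\[
\|G_0\|_2\lesssim c\big(3^{-r}+(3/4)^{4r^2}\big)\|f\|_2\lesssim c\,3^{-r}\|f\|_2,
\]
as desired.\qed

\section{Heat sources on a space-filling curve: Proof of Theorem \ref{ThmConverse}}\label{SecLower}

Given an integrable function $f\ge0$ on $(0,1)$, let
\[
E_j=\{\exp(4^j)\le f<\exp(4^{j+1})\},\qquad\alpha_j=\int_{E_j}f.
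\]
Then $f\in L\log\log L$ if and only if $\sum_jj\alpha_j<\infty$. The main step is to make finitely many of these layers act at the same time and place.

\begin{proposition}\label{PropExample}
Let $\cJ$ be a nonempty finite set of integers $j\ge6$ with $0<\alpha_j\le1$, and let $\delta=2^{-\max\cJ}$. There exist a strongly continuous semigroup $\{T_t\}$ of symmetric Markov kernels on a standard probability space, and a function $F$ with the same distribution as $\sum_{j\in\cJ}f\mathbf 1_{E_j}$, such that
\[
\max_{t\in\{\delta,2\delta,\dots,1\}}T_tF\ge c\sum_{j\in\cJ}j\alpha_j
\]
on a set of measure at least $1/4$. The constant $c>0$ is absolute.
\end{proposition}

We prove this in Section \ref{SubExample}, after deriving the theorem from it.

\begin{proof}[Proof of Theorem \ref{ThmConverse}]
We have $\sum\alpha_j<\infty$ and $\sum j\alpha_j=\infty$. So there are disjoint sets $\cJ_l$, $l\ge1$, as in Proposition \ref{PropExample}, with $\sum_{j\in\cJ_l}j\alpha_j\ge l$. Let $X_l$, $T^{(l)}_t$, $F_l$, $\delta_l$ be the corresponding objects. We regard $F_l$ as a function on $\prod_lX_l$. In case (a) we take $T_t=\bigotimes_lT^{(l)}_{lt}$, and in case (b) we take $P=\bigotimes_lT^{(l)}_{\delta_l/2}$.

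Let $F=\sup_lF_l$. Since the sets $\cJ_l$ are disjoint,
\[
\PP(F>\lambda)\le\sum_l\PP(F_l>\lambda)\le|\{f>\lambda\}|,\qquad\lambda>0.
\]
Adjoin a factor $(0,1)$ on which the operators act trivially. By the quantile coupling we can then increase $F$ to a function with exactly the distribution of $f$, which we still call $F$.

Since $F\ge F_l$, there are independent events of probability at least $1/4$, the $l$-th of which implies $T_tF\ge cl$ for some rational $t\le1/l$ in case (a), and $P^{2n}F\ge cl$ for some $n$ in case (b). By the Borel--Cantelli lemma, almost every point belongs to infinitely many of them. Each individual average of $F$ is finite a.e., so the upper limits are infinite a.e.

For case (c) we first convert each factor into an action of $\mathbb F_k$. Fix $l$, and drop it from the notation for $X_l$, $T^{(l)}_t$, $F_l$, $\delta_l$. Let $M$ be a large integer, and put $\varepsilon=\delta/(2M)$. Let $(\omega_g)_{g\in\mathbb F_k}$ be the stationary Markov chain indexed by the Cayley tree, with state space $X$ and transition kernel $T_\varepsilon$. Because $T_\varepsilon$ is symmetric, the law of $\omega$ is invariant under the shifts $(g\omega)_h=\omega_{g^{-1}h}$.

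The function $\tilde F(\omega)=F(\omega_{\mathrm{id}})$ is bounded and has the distribution of $F$. Fix $t\in\{\delta,\dots,1\}$, and let $n=t/\varepsilon$, an even integer. Then $\E[\sigma_n\tilde F\mid\omega_{\mathrm{id}}]=T_tF(\omega_{\mathrm{id}})$. Let $\Lambda$ be the length of the common initial segment of two independent uniform reduced words of length $n$. The distance between these words is $2n-2\Lambda$, so
\[
\|\sigma_n\tilde F-T_tF(\omega_{\mathrm{id}})\|_2^2=\E_\Lambda\langle F,T_{2t-2\varepsilon\Lambda}F\rangle-\langle F,T_{2t}F\rangle.
\]
We have $\PP(\Lambda\ge i)\le(2k-1)^{-i}$. By strong continuity, the right-hand side tends to $0$ as $M\to\infty$. There are only finitely many values of $t$. Hence, for $M$ large, $\sup_n\sigma_{2n}\tilde F\ge cl/2$ with probability at least $1/8$.

We now let $\mathbb F_k$ act diagonally on the product of these systems, and conclude as in case (b).
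\end{proof}

\subsection{Proof of Proposition \ref{PropExample}}\label{SubExample}

\emph{The delay.} Let $\xi_t$ be the continuous-time Markov chain on
\[
V=\{0\}\cup\{(j,h):j\in\cJ,\ h\ge1\}
\]
with the following jumps, where $(j,0)$ stands for $0$. From $(j,h)$, $h\ge1$, it moves to $(j,h-1)$ at rate $2\cdot4^j$ and to $(j,h+1)$ at rate $4^j$. From $0$ it moves to $(j,1)$ at rate $2^j$. This chain is reversible for the probability $\pi$ with $\pi(j,h)=2^{-j-h}\pi(0)$, and $\pi(0)\ge1/2$.

Let $\tau$ be the hitting time of $0$, and let $\ell_t$ be the time spent at $0$ before $t$. Starting from $(j,h)$, $\tau$ is a sum of $h$ independent passage times of a biased random walk. Each has mean $4^{-j}$ and variance $3\cdot16^{-j}$. Hence, if $h=\lceil4^js\rceil$ with $0<s\le1$, then
\begin{equation}\label{arrival}
\E_{(j,h)}(\tau-s)^2\le4\cdot4^{-j}.
\end{equation}
By reversibility, $\PP_0(\xi_u=0)\ge\pi(0)\ge1/2$ for every $u$. Therefore
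\[
\E_0[\ell_u;\,\xi_u=0]=\int_0^u\PP_0(\xi_v=0)\,\PP_0(\xi_{u-v}=0)\dd v\ge\frac u4 .
\]
Since $\ell_u\le u$, we deduce that
\begin{equation}\label{occupation}
\PP_0(\xi_u=0,\ \ell_u\ge u/8)\ge1/8,\qquad u>0.
\end{equation}

\emph{The semigroup.} Let $B$ be an independent standard Brownian motion on $\mathbb T^2=\mathbb R^2/\mathbb Z^2$, started at the origin. Its transition density satisfies
\begin{equation}\label{gauss}
p_u(y,y')\ge(2\pi u)^{-1}e^{-|y-y'|^2/(2u)}.
\end{equation}
Let $S_t$ be the semigroup of the Markov process $(\xi_t,y+B_{\ell_t})$ on $V\times\mathbb T^2$. Thus the planar coordinate moves only while $\xi_t=0$. This semigroup is strongly continuous. It is symmetric for $\pi\times\mathrm dy$, because reversing the path of $\xi$ on $[0,t]$ preserves both its stationary law and $\ell_t$.

\emph{The source.} Identify $\mathbb T^2$ with $[0,1)^2$, and let $s(y)\in[0,1]$ be the first time at which Hilbert's space-filling curve visits $y$. The curve is measure-preserving, injective outside a null set, and H\"older continuous of order $1/2$. Consequently $s(y)$ is uniformly distributed, and
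\begin{equation}\label{hilbert}
|y-y'|^2\lesssim|s(y)-s(y')|.
\end{equation}
Put $h_j(y)=\lceil4^js(y)\rceil$. Define $g=\alpha_j/\pi(j,h_j(y))$ at the points $((j,h_j(y)),y)$ with $j\in\cJ$ and $s(y)>0$, and $g=0$ elsewhere. The part of $g$ with index $j$ has integral $\alpha_j$, and its values are at most $2^{1+j+4^j}\le\exp(4^j)$.

By the symmetry of $S_t$, for each $t$ and a.e. $y$,
\begin{equation}\label{density}
\pi(0)S_tg(0,y)\ge\sum_{j\in\cJ}\alpha_j\int_{\mathbb T^2}\E_{(j,h_j(y'))}\big[p_{\ell_t}(y,y');\ \xi_t=0,\ \ell_t>0\big]\dd y'.
\end{equation}
Suppose that $s(y)\ge1/2$, and let $t$ be the least multiple of $\delta$ with $t\ge s(y)$. Consider $y'$ with $0<s(y')\le s(y)-8\cdot2^{-j}$, and put $\theta=t-s(y')\ge8\cdot2^{-j}$.

By \eqref{arrival} and Chebyshev's inequality, $t-\tau\in[\theta/2,3\theta/2]$ with probability at least $3/4$. We apply the strong Markov property at $\tau$, together with \eqref{occupation}. It follows that, with probability at least $3/32$,
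\[
\xi_t=0\qquad\text{and}\qquad\theta/16\le\ell_t\le3\theta/2 .
\]
By \eqref{hilbert}, $|y-y'|^2\lesssim\theta$. So \eqref{gauss} shows that the expectation in \eqref{density} is $\gtrsim1/\theta$. Since $t\ge1/2$ and $t-s(y)\le2^{-j}$, we obtain
\begin{equation}\label{green}
S_tg(0,y)\gtrsim\sum_{j\in\cJ}\alpha_j\int_0^{s(y)-8\cdot2^{-j}}\frac{\mathrm ds'}{t-s'}\ge\sum_{j\in\cJ}\alpha_j\log\frac{2^j}{18}\gtrsim\sum_{j\in\cJ}j\alpha_j .
\end{equation}
The set $\{0\}\times\{s\ge1/2\}$ has measure at least $1/4$.

\emph{The distribution.} Adjoin an independent coordinate in $(0,1)$, which is resampled uniformly at rate $1$, and let $T_t$ be the resulting semigroup. Let $\mu_j=\alpha_j/|E_j|\ge\exp(4^j)$ be the mean of $f$ on $E_j$.

On the fibre above $((j,h_j(y)),y)$ we have $g/\mu_j\le1$. On the interval $(0,g/\mu_j)$ of this fibre, let $F$ be a rescaled copy of the decreasing rearrangement of $f|_{E_j}$. Let $F=0$ at all other points. The intervals with index $j$ have total measure $\alpha_j/\mu_j=|E_j|$, so $F$ has the required distribution.

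The mean of $F$ on each fibre is $g$. Hence $T_tF\ge(1-e^{-t})S_tg$. Since the times in \eqref{green} are at least $1/2$, the proposition follows.\qed

\section{Examples and Applications of Theorem \ref{ThmMain} and Proposition \ref{PropSparse}}\label{SecAppl}

\subsection{Sparse sets of times}

Take $\varepsilon=1/2$ in Proposition \ref{PropSparse}, and use the finite approximation and the non-backtracking operator from the proof of Theorem \ref{ThmMain}. This gives an inequality on the whole of $L^1$.

\begin{corollary}\label{CorSparse}
Let $P$ be a symmetric contraction, and let $\cN$ have at most $2^K$ points in each dyadic block, where $K\ge1$. Then
\[
m\Big(\Big\{\sup_{n\in\cN}|P^nf|>\lambda\Big\}\Big)\lesssim\frac K\lambda\|f\|_1,\qquad\lambda>0.
\]
The same inequality holds with $\sigma_n$ in place of $P^n$.
\end{corollary}

In particular, $T_{2^{-j}}f\to f$ a.e. and $\sigma_{2^j}f$ converges a.e., for every $f\in L^1$. Also, the weak-type $(1,1)$ constant of $\max_{n\le N}|P^nf|$ is $O(\log N)$ for $N\ge2$. This order is optimal, by Proposition \ref{PropExample} with $\cJ=\{j\}$, $P=T_\delta$ and $N=2^j$.

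\subsection{Heat and Ornstein--Uhlenbeck semigroups}

Theorem \ref{ThmMain} involves no geometric assumption. It applies, with one and the same constant, to the heat semigroup of every Riemannian manifold, and to the Ornstein--Uhlenbeck semigroup in every finite or infinite dimension. In all these cases the pointwise hypothesis of \cite[Theorem 1.1(ii)]{DM} is satisfied when $p=1$ and $f\in L\log\log L$. Theorem \ref{ThmConverse} concerns the class of all symmetric semigroups, and does not rule out a weak-type $(1,1)$ inequality for a particular one.

\subsection{Finite Markov chains}

Let $m$ be a probability on a finite set, with all atoms at least $m_0>0$. If $\lambda\ge\|f\|_1$, then $|f|/\lambda\le1/m_0$, while the range $\lambda<\|f\|_1$ is trivial. So \eqref{main} gives
\[
\sup_{\lambda>0}\lambda\,m(\{T^*f>\lambda\})\lesssim\log\log(e^e+1/m_0)\,\|f\|_1
\]
for every Markov chain that is reversible for $m$. For the noise semigroup on $\{-1,1\}^n$, $n\ge2$, the constant is $O(\log n)$.\footnote{As far as we recall, a bound $O(\log n)$ for the heat semigroup on $\mathbb R^n$ was announced by Spector and Stockdale in 2026. It is not used here.}

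\subsection{Alternating conditional expectations}

Let $\E_1$ and $\E_2$ be conditional expectations on a probability space. Then $P=\E_1\E_2\E_1$ is a symmetric contraction, and $(\E_1\E_2)^{n+1}=P^n\E_2$ for $n\ge1$. Burkholder and Chow \cite{BC} proved that $(\E_1\E_2)^nf$ converges a.e. for $f\in L^2$. By \eqref{main} and Jensen's inequality, their theorem extends to every $f\in L\log\log L$.

\end{document}
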